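\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\et}{\boldsymbol{\eta}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Global Strichartz estimates]
{Global Strichartz Estimates up to the Endpoint\\ Outside Weakly Convex Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper shows that the Strichartz estimates of Minkowski space, including the endpoint, hold globally in space and time outside every smooth convex obstacle. The curvature of the obstacle may vanish to any order, the dimension is any $n\ge2$, and the boundary condition may be Dirichlet or Neumann. Following Smith and Sogge \cite{SS2}, we allow a compactly supported perturbation of the metric, and consider
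\begin{equation}\label{wave}
\begin{cases}
\partial_t^2u-\Delta u=F\,,\quad (t,x)\in\R\times\Omega\,,\\
u(0,\cdot)=f\,,\quad \partial_tu(0,\cdot)=g\,,\\
u=0\ \text{ on }\partial\Omega\,,\quad\text{or}\quad\partial_\nu u=0\ \text{ on }\partial\Omega\,.
\end{cases}
\end{equation}
The domain $\Omega\subset\R^n$ is connected, and its complement is a smoothly bounded compact subset of $|x|<R$, possibly empty. The metric $\g$ is smooth, independent of $t$, and Euclidean for $|x|\ge R$. We write $\Delta$ for its Laplace--Beltrami operator with the chosen boundary condition, and $\Lambda=\sqrt{-\Delta}$.

There are two geometric assumptions. The first is that $\partial\Omega$ is concave in the weak sense. In normal coordinates $(r,y)$, with $r$ the distance to the boundary, the dual metric is $\xi^2+\g^{ij}(r,y)\eta_i\eta_j$, and we require
\begin{equation}\label{concave}
\partial_r\g^{ij}(0,y)\,\eta_i\eta_j\le0\quad\text{for all }y,\eta\,.
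\end{equation}
The second is nontrapping: the generalized geodesics of \cite{MS} leave $|x|\le R$ in uniformly bounded time. Both hold for the Euclidean metric outside a smooth convex body.

The proof uses no diffractive parametrix. We compare $u$ with a solution for a smooth extension of the metric across the boundary, and Green's formula reduces the comparison to bounds for the traces of the two solutions. At frequency $\lambda$, and within distance $\lambda^{-1/2}$ of the boundary, a tangential wave packet transform turns the wave operator into a family of operators $i\partial_s+\partial_x^2+\kappa(s)x$ in one space dimension. Condition \eqref{concave} says that $\kappa\ge0$. The main work is to find a space for the traces in which the estimates are uniform over all nonnegative $\kappa$.

We call $(p,q)$ admissible if $2\le p\le\infty$, $2\le q<\infty$, and
$$
\tfrac2p\le(n-1)\theta\,,\qquad\text{where }\ \theta=\tfrac12-\tfrac1q\,,
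$$
and sharp if equality holds. We put $\gamma=n\theta-\frac1p$, and define $\tilde\gamma$ in the same way from a second pair $(\tilde p,\tilde q)$.

\begin{theorem}\label{main}
For any two admissible pairs, solutions of \eqref{wave} satisfy
$$
\|u\|_{L^p_tL^q_x(\R\times\Omega)}\le C\Bigl(\|\Lambda^\gamma f\|_{L^2}+\|\Lambda^{\gamma-1}g\|_{L^2}+\|\Lambda^{\gamma+\tilde\gamma-1}F\|_{L^{\tilde p'}_tL^{\tilde q'}_x(\R\times\Omega)}\Bigr)\,.
$$
\end{theorem}

For $n\ge4$ this includes the double endpoint $p=\tilde p=2$, $q=\tilde q=\frac{2(n-1)}{n-3}$. The same argument applies to the Schr\"odinger equation.

\begin{theorem}\label{schr}
Suppose that $2\le p\le\infty$, $2\le q<\infty$, $\frac2p=n\theta$, and likewise for $(\tilde p,\tilde q)$. Then solutions of $i\partial_tu+\Delta u=F$, $u(0,\cdot)=f$, satisfy
$$
\|u\|_{L^p_tL^q_x(\R\times\Omega)}\le C\bigl(\|f\|_{L^2}+\|F\|_{L^{\tilde p'}_tL^{\tilde q'}_x(\R\times\Omega)}\bigr)\,.
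$$
\end{theorem}

The new ingredient is a local estimate. Fix two sharp pairs with $q,\tilde q>2$, and for a frequency $\lambda$ set
$$
\|u\|_S=\lambda^{-\gamma}\|u\|_{L^pL^q}+\lambda^{-\tilde\gamma}\|u\|_{L^{\tilde p}L^{\tilde q}}\,.
$$
A prime on a space denotes its dual, and $D=-i\partial$. The letter $\K$ stands for a compact set of frequencies on which $\tau$, the variable dual to $t$, is positive.

\begin{theorem}\label{local}
Let $\g^{ij}(r,y)$ be smooth and positive definite on $\R^n$, equal to $\delta^{ij}$ off a compact set, and satisfy \eqref{concave}. For $\lambda\ge1$ put
$$
P=\lambda^{-1}\bigl(D_t^2+\partial_r^2+\partial_i\g^{ij}\partial_j\bigr)\,.
$$
Suppose that $u,\partial_r^2u\in L^2$ on $r>0$, that $u$ or $\partial_ru$ vanishes at $r=0$, and that the Fourier transform of $u$ in $(t,y)$ is supported in $\lambda\K$. Then, with $C$ independent of $\lambda$,
\begin{equation}\label{apriori}
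\|u\|_S\le C\bigl(\|u\|_{L^2}+\|Pu\|_{S'+L^2}\bigr)\,.
\end{equation}
\end{theorem}

We use the following known results, together with the Minkowski estimates of Keel and Tao \cite{KT}.

\smallskip\noindent{\bf Local estimates without boundary} (\cite{KT}, \cite{T3}, \cite[\S2]{KoT}). {\it Let $h$ be a smooth metric on $\R^n$, Euclidean off a compact set, and let $\lambda\ge1$. Then \eqref{apriori} holds on $\R^{1+n}$, with $P=\lambda^{-1}(D_t^2+\Delta_h)$, if the full Fourier transform of $u$ is supported in $\lambda\K$. Also, if $Q$ is a smooth Fourier cutoff to $|\xi|\lesssim\lambda$, then for admissible pairs
\begin{equation}\label{half}
\|Qe^{it\sqrt{-\Delta_h}}f\|_{L^p([0,1];L^q)}\le C\lambda^\gamma\|f\|_{L^2}\,.
\end{equation}
The same is true for operators in divergence form.}

\smallskip\noindent{\bf Nontrapping resolvent estimate} (\cite{MS}, \cite{V}; see also \cite{B1}). {\it If $\chi$ is a compactly supported cutoff and $c>0$, then}
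\begin{equation}\label{nontrap}
\|\chi(\Delta+z^2)^{-1}\chi\|_{L^2\to L^2}\le C|z|^{-1}\,,\qquad \operatorname{Re}z\ge c\,,\quad 0<|\operatorname{Im}z|\le1\,.
\end{equation}

For a strictly concave boundary and the Dirichlet condition, Smith and Sogge proved the local estimates away from the endpoint in \cite{SS1}, using the Melrose--Taylor parametrix. They made these global for odd $n$ in \cite{SS2}. Burq \cite{B2} and Metcalfe \cite{M} treated even $n$; see also \cite{HMSSZ}, and \cite{SSW} for $n=2$. Ivanovici \cite{I1} obtained the non-endpoint Schr\"odinger estimates in the same geometry, and Lafontaine \cite{L} has lossless estimates outside several strictly convex obstacles, a trapping case which we do not cover. Blair \cite{Bl} treated the Neumann condition on a strictly concave boundary for pairs that are not sharp. For general boundaries, a smaller range of pairs is due to Blair, Smith and Sogge \cite{BSS}.

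The dispersive estimate, which would give the endpoint, is known in $\R^3$ outside a ball \cite{IL,I3} and, for waves, outside a circular cylinder \cite{II}. It fails outside a ball when $n\ge4$ \cite{IL,I3}. To our knowledge, Theorem \ref{main} is new in each of three respects: the endpoint, even for a ball; the sharp pairs under the Neumann condition; and the removal of strictness from \eqref{concave}.

Condition \eqref{concave} cannot be weakened in low dimensions. If it fails at one point and $n\in\{2,3,4\}$, Ivanovici \cite{I2} has shown that the Dirichlet estimate is false, even locally in time, for every sharp pair with $q>4$. So, in these dimensions, a nontrapping Dirichlet problem satisfies all the Minkowski estimates if and only if \eqref{concave} holds. We do not know whether \eqref{concave} is necessary for $n\ge5$.

Several of our tools have a history. The wave packet conjugation is that of Tataru \cite{T2} and Smith \cite{S}. Our trace space plays the role of the spaces in Tataru's trace theorem for curved boundaries \cite{T1}. Complex scaling up to a convex boundary comes from Harg\'e--Lebeau \cite{HL} and Sj\"ostrand--Zworski \cite{SZ}, and the Mellin splitting into incoming and outgoing parts from Mourre and Perry; see \cite{Pe}. The passage from local to global estimates follows \cite{SS2,B2}, with mixed local energy and Strichartz bounds as in \cite{MT} replacing the Christ--Kiselev lemma.

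Finally, a remark on the norms. They are defined by the spectral theorem, so no restriction on $\gamma$ is needed, and it suffices to consider data with compact spectral support in $(0,\infty)$. For $n\ge3$ and $|\gamma|\le1$ the Dirichlet norms agree with those of \cite{SS2}, by Hardy's inequality and interpolation. For either boundary condition the Nash inequality holds on $\Omega$, so the heat kernel has Gaussian upper bounds for all time \cite{D}. Hence, for $\varphi\in C_c^\infty(0,\infty)$ and every $k$, the kernel of $\varphi(\Lambda/\lambda)$ is $O(\lambda^n\la\lambda(x-x')\ra^{-k})$, and the Bernstein and Littlewood--Paley inequalities hold for $\Lambda$; see \cite{DOS}.

\section{Global Strichartz Estimates}

Here we deduce Theorem \ref{main} from Theorem \ref{local}. Given $\lambda>0$, put
$$
\ell=\max(1,\lambda^{-1})\,,\qquad w(x)=\ell^{-1/2}\la x/\ell\ra^{-1}\,,\qquad\|u\|_W=\|wu\|_{L^2_{t,x}}\,,
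$$
and $P_\epsilon=\lambda^{-1}\bigl((D_t-i\epsilon)^2+\Delta\bigr)$, where $\epsilon$ is real and $0<|\epsilon|\ll\min(1,\lambda)$. No constant will depend on $\lambda$ or $\epsilon$. A superscript $e$ marks the Euclidean version of an operator. Let $\chi$ be a cutoff at scale $\ell$, equal to $1$ for $|x|\le2R\ell$ and supported in $|x|<3R\ell$.

\begin{lemma}\label{res}
If $\operatorname{Re}z\approx\lambda$ and $0<|\operatorname{Im}z|\ll\min(1,\lambda)$, then $\mathcal R=(\Delta+z^2)^{-1}$ satisfies $\|w\mathcal Rw\|_{L^2\to L^2}\lesssim\lambda^{-1}$.
\end{lemma}

\begin{proof}
The classical limiting absorption principle gives this bound for $\mathcal R^e$ and for $\lambda^{-1}\nabla\mathcal R^e$. By the identity
$$
\mathcal R=(1-\chi)\mathcal R^e(1-\chi)+\mathcal R\bigl(2\chi-\chi^2+[\Delta,\chi]\mathcal R^e(1-\chi)\bigr)
$$
and its transpose, we may replace $w$ by $\ell^{-1/2}1_{|x|<3R\ell}$. For $\lambda$ bounded below, the result is then \eqref{nontrap}.

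Suppose that it fails along a sequence $\lambda_k\to0$. After rescaling we have solutions of $(\Delta_k+z_k^2)u_k=f_k$ on $\lambda_k\Omega$, where $z_k\to z$ with $\operatorname{Re}z>0$. The $f_k$ are supported in $|x|\le3R$ and tend to $0$ in $L^2$, while $u_k$ has norm $1$ in $L^2(|x|<3R)$. Since
$$
(1-\chi)u_k=\mathcal R^e\bigl((1-\chi)f_k-[\Delta,\chi]u_k\bigr)\,,
$$
the $u_k$ are bounded in $L^2_{\rm loc}$, and hence in $H^1_{\rm loc}$. The domains $\lambda_k\Omega$ have uniformly bounded $H^1$ extension operators. A subsequence therefore converges in $L^2_{\rm loc}$ to a nonzero $u\in H^1_{\rm loc}(\R^n)$, which solves $(\Delta^e+z^2)u=0$ off the origin. A point has capacity zero, so the equation holds everywhere. The last display shows that $u$ satisfies a radiation condition, so $u=0$, a contradiction.
\end{proof}

\begin{lemma}\label{mink}
If $v\in L^2(\R^{1+n})$ has Fourier support in $\lambda\K$, then $\|v\|_S\lesssim\|P^e_\epsilon v\|_{S'+W'}$.
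\end{lemma}

\begin{proof}
Let $G$ be $(P^e_\epsilon)^{-1}$ composed with a smooth cutoff to a neighborhood of $\lambda\K$. The part of $G$ with $|\xi|\ll\lambda$ is elliptic and is handled by Young's inequality. After a finite decomposition, we may thus assume that $|\xi_1|\approx\lambda$ on the support of the cutoff. Then $G:S'\to S$ by \cite{KT}, since $e^{-|\epsilon t|}$ is an average of modulations.

Let $v=GF$, $a=\arctan(x_1/A\ell)$, and $M=a\partial_1+\partial_1a$. We have
$$
4\|(a')^{1/2}\partial_1v\|_{L^2}^2-\la a'''v,v\ra=-2\operatorname{Re}\la(D_t^2+\Delta^e)v,Mv\ra\lesssim\lambda^2\|F\|_{S'}\|v\|_S\,,
$$
where the terms containing $\epsilon$ are controlled by $|\epsilon|\,\|v\|^2_{L^2}\lesssim|\operatorname{Im}\la P^e_\epsilon v,v\ra|$. Now $\lambda\|(a')^{1/2}v\|_{L^2}\lesssim\|(a')^{1/2}\partial_1v\|_{L^2}$ and $|a'''|\lesssim A^{-2}\lambda^2a'$. For large fixed $A$ we conclude that $G:S'\to W$. Duality, with $\epsilon$ replaced by $-\epsilon$, gives $G:W'\to S$.
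\end{proof}

Fix a real $\psi\in C_c^\infty(\frac18,8)$ equal to $1$ on $[\frac14,4]$, and let $\Psi=\psi(D_t/\lambda)\psi(\Lambda/\lambda)$.

\begin{lemma}\label{glue}
If $u\in\Psi L^2(\R\times\Omega)$, then $\|u\|_S\lesssim\|u\|_W+\|P_\epsilon u\|_{S'+W'}$.
\end{lemma}

\begin{proof}
The left side is finite by Bernstein's inequality. Elliptic regularity and the spectral localization give $\|\nabla u\|_S\lesssim\lambda\|u\|_S$ and $\|\nabla u\|_W\lesssim\lambda\|u\|_W$, where for $\lambda<1$ the left sides are taken over $|x|\ge2R\ell$.

Let $Q$ be a smooth Fourier cutoff to $|\xi|\lesssim A\lambda$. Then $(1-Q)(1-\chi)u$ has norm at most $CA^{-1}\|u\|_S$ in $S$, with $C$ independent of $A$. We absorb this by taking $A$ large. Lemma \ref{mink} bounds $Q(1-\chi)u$, because $\|\lambda^{-1}[\Delta,\chi]u\|_{W'}\lesssim\|u\|_W$.

If $\lambda<1$, the kernel bounds for $\Psi$ give $\|\chi u\|_S\lesssim\|u\|_W$. If $\lambda\ge1$, write $\chi=\sum\chi_j$, with each $\chi_j$ supported in a chart and independent of $r$ near the boundary. In a boundary chart, extend the metric as $\beta\g^{ij}+(1-\beta)\delta^{ij}$, where the cutoff $\beta$ is independent of $r$ near $r=0$. This preserves \eqref{concave}. Let $Q$ now cut off to $|\eta|\lesssim A\lambda$, absorb $(1-Q)\chi_ju$ as before, and apply Theorem \ref{local} to $Q\chi_ju$. The commutators, the first order terms of $\Delta$, and the terms containing $\epsilon$ are all $O(\|u\|_W)$ in $L^2$. Interior charts are treated in the same way by the estimate without boundary.
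\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G_\epsilon=P_\epsilon^{-1}\Psi$, so that $G_\epsilon^*=G_{-\epsilon}$. By Lemma \ref{res} and Plancherel's theorem, $G_\epsilon:W'\to W$. Lemma \ref{glue} then gives $G_\epsilon:W'\to S$, and duality gives $G_\epsilon:S'\to W$. A second application of Lemma \ref{glue} gives $G_\epsilon:S'\to S$.

Take $\varphi\in C_c^\infty(\frac12,2)$, and consider $(D_t-i\epsilon-\Lambda)^{-1}\varphi(\Lambda/\lambda)$. Its product with $\psi(D_t/\lambda)$ is $G_\epsilon$ composed with an operator bounded on $S'$. Its product with $1-\psi(D_t/\lambda)$ is convolution in $t$ with $k(\lambda t,\Lambda/\lambda)$, where $k$ is bounded and rapidly decreasing in the first variable, and smooth and compactly supported in the second. This maps $S'$ to $S$ by the inequalities of Young and Bernstein. Letting $\epsilon\to\pm0$, we obtain
$$
\Bigl\|\int_{\pm(t-s)>0}e^{i(t-s)\Lambda}\varphi(\Lambda/\lambda)F(s)\,ds\Bigr\|_S\lesssim\|F\|_{S'}\,.
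$$
Adding the two estimates and using $TT^*$ gives $\|e^{it\Lambda}\varphi(\Lambda/\lambda)f\|_S\lesssim\|f\|_{L^2}$. This and its dual cover the cases where one pair is $(\infty,2)$. Bernstein's inequality gives the pairs that are not sharp, and complex conjugation gives the bounds for $e^{-it\Lambda}$. Since $p,q\ge2\ge\tilde p',\tilde q'$, the Littlewood--Paley inequalities allow us to sum over dyadic $\lambda$.
\end{proof}

\section{Half-line estimates imply local estimates}

In this section we derive Theorem \ref{local} from a proposition on the model operators
$$
L=i\partial_s+\partial_x^2+\kappa(s)\,x\,,\qquad L_\pm=L\pm i\,.
$$
From now on $x$ is a scalar variable. The function $\kappa\ge0$ is smooth and bounded, with bounded derivatives, but \emph{no constant may depend on $\kappa$}.

Write $u^0$ and $u^1$ for the traces of $u$ and $\partial_xu$ at $x=0$. Call $u$ regular on a half-plane $\pm x>0$ if it vanishes for large $|x|$ and $u,u_s,u_{xx}\in L^2$ there. Let $\HH=L^2H^{1/2}_x$, and let $\HH'_c$ consist of the elements of $L^2H^{-1/2}_x$ supported in $|x|\le5$. Unmarked norms are $L^2$ norms. For $z\in L^2$ on $x>0$, put
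$$
\|z\|_\X=\|m^{1/2}xz_x\|+\|m^{-1/2}xz_{xs}\|\,,\qquad m=1+x^{-2}+\kappa(s)x\,.
$$

\begin{proposition}\label{model}
There are a Hilbert space $\T\subset L^2(\R)$, containing $u^0$ for every regular $u$, and an isomorphism $N:\T\to\T'$, with $N$ and $N^{-1}$ uniformly bounded, such that the following hold.

{\rm(a)} For each $f\in\T$ there is a function $Z$ on $x>0$ such that
$$
\la L_+u,Z\ra=\la Nu^0-u^1,f\ra\quad\text{for all $u$ regular on $x>0$.}
$$
On $0<x<2$ we have $Z=\Pi v+z$, where $v$ is a function on $\R^2$ supported in $|x|\le5$, and $\Pi$ is a fixed operator in $x$, bounded on $L^q(\R_+)$ for $1<q<\infty$. For each fixed $\beta\in C_c^\infty(0,2)$,
$$
\|Z\|+\|\beta Z\|_\HH+\|z\|_\X+\|v\|+\|Lv\|_{L^2+\HH'_c}\lesssim\|f\|_\T\,.
$$

{\rm(b)} Suppose that $u$ is regular on $x<0$, and that $L_+u=F_1+F_2$ there, with $F_2$ supported in $x<0$. Then
$$
\|u^0\|_\T\lesssim\|Nu^0-u^1\|_{\T'}+\|F_1\|+\|F_2\|_{\HH'_c}\,.
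$$
\end{proposition}

The proof is given in Section 4. To apply the proposition, set $x=\lambda^{1/2}r$ and multiply functions by $\lambda^{-1/4}$. This preserves $L^2$ norms, and replaces $\gamma$ by $\gamma-\theta/2$ in the definition of $S$, and similarly for $\tilde\gamma$. Call a function localized if its Fourier transform in $(t,y)$ is supported in $\lambda\K$; the set $\K$ will be enlarged finitely many times. Taylor's formula gives
$$
P=\partial_x^2+P_0+xK+E(x)\,,
$$
where
$$
P_0=\lambda^{-1}\bigl(D_t^2+\partial_i\g^{ij}(0,y)\partial_j\bigr)\,,\qquad K=\lambda^{-3/2}\,\partial_i\,\partial_r\g^{ij}(0,y)\,\partial_j\,.
$$
By \eqref{concave}, $K\ge0$. The operator $E(x)$ is symmetric, and on localized functions $\|E(x)\|\lesssim x^2$ and $\|E'(x)\|\lesssim|x|$.

\begin{lemma}\label{smooth}
Fix $x_0\in\R$ and $\beta\in C_c^\infty(x_0,\infty)$. If $u$ is localized and $u,u_{xx}\in L^2$ on $x>x_0$, then, with all norms taken over $x>x_0$,
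$$
\|\beta u\|_\HH^2\lesssim\|u\|^2+\|Pu\|_{S'+L^2}\|u\|_{S\cap L^2}\,.
$$
\end{lemma}

\begin{proof}
Choose a smooth $\phi\ge0$, vanishing on a neighborhood of $(-\infty,x_0]$ and constant for large $x$, with $(\phi^2)'\ge|\beta|^2$. Put $\varrho(x)=x-x_0+1$, and let $M$ have the principal value kernel
$$
M(x,x')=\frac{\phi(x)\phi(x')}{x-x'}\,\exp\bigl(-(\varrho(x)^2-\varrho(x')^2)^2\bigr)\,.
$$
This is a skew-adjoint operator with Weyl symbol $-i\pi\phi^2\operatorname{erf}(\xi/4\varrho)$ modulo $S^{-2}_{1,0}$. It lies in $OPS^0_{1,0}$, so it is bounded on $S$ and on $L^2$. We have $2\operatorname{Re}\la Pu,Mu\ra=\la[P,M]u,u\ra$, and we examine the terms of $P$.

First, $M$ commutes with $P_0$. Second, $[x,M]$ has a positive semidefinite kernel, because the Gaussian is a positive definite function. Hence $[xK,M]=K\otimes[x,M]\ge0$. Third, on localized functions the kernel of $[E,M]$ has norm at most $C\Sigma\,e^{-\Sigma^2(x-x')^2}$, where $\Sigma=\varrho(x)+\varrho(x')$. It is therefore bounded, by Schur's test. Last, $[\partial_x^2,M]$ has symbol $2\pi(\phi^2)'\la\xi\ra$ modulo $S^0_{1,0}$. The sharp G\aa rding inequality finishes the proof.
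\end{proof}

\begin{lemma}\label{free}
The following hold on the whole space.

{\rm(a)} If $F\in S'\cap L^2$ is localized, there is a localized $v$, with $v_{xx}\in L^2$, such that $Pv=F+e$ and, for each fixed $\beta\in C_c^\infty(\R)$,
$$
\|v\|_{S\cap L^2}+\|\beta v\|_\HH+\|e\|\lesssim\|F\|_{S'}\,.
$$

{\rm(b)} If $u\in L^2$ is localized, then $\|u\|_S\lesssim\|u\|+\|Pu\|_{L^2+\HH'_c}$.
\end{lemma}

\begin{proof}
We first check \eqref{apriori} for a localized Schwartz function $u$, working in the variable $r$. Let $B$ be the right side of \eqref{apriori}. Split $u=u_1+u_2$ by a smooth cutoff at normal frequency $A\lambda$. Its commutator with $P$ is $L^2$ bounded on localized functions. The estimate without boundary thus applies to the low frequency part $u_1$.

On localized functions, the tangential part of $\lambda P$ has norm $O(\lambda^2)$ on $S'+L^2$. For $A$ large it can be absorbed in $\partial_r^2u_2$, which gives $\|\partial_r^2u_2\|_{S'+L^2}\lesssim\lambda B$. Young's inequality then gives $\|u_2\|_S\lesssim B$.

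Now let $Q$ be a smooth real tangential Fourier cutoff with $QF=F$. Since $[P,Q]$ is bounded on $L^2$, we have for all Schwartz $u$
$$
|\la u,F\ra|\lesssim\|F\|_{S'}\bigl(\|u\|+\|Pu\|_{S'+L^2}\bigr)\,.
$$
The Hahn--Banach theorem provides $v$ and $e$, and we may replace $v$ by $Qv$. The equation gives $v_{xx}\in L^2$, and Lemma \ref{smooth} bounds $\beta v$. This proves (a). Part (b) follows from $\la u,F\ra=\la Pu,v\ra-\la u,e\ra$.
\end{proof}

We next introduce the wave packet transform. Write $\y=(t,y)$ and $\et=(\tau,\eta)$, and let $H$ be the Hamilton field of $p_0=\tau^2-\g^{ij}(0,y)\eta_i\eta_j$. For small $c>0$ put
$$
\mathcal U=\{(\y,\et):\ c<\tau<c^{-1},\ |p_0|<c^{-1}\}\,.
$$
The flow of $\partial_s=-H$ preserves $\mathcal U$ and Lebesgue measure, and $Ht=2\tau$. It therefore identifies $\mathcal U$ with $\R_s\times(\mathcal U\cap\{t=0\})$, with a product measure. Take a Schwartz function $G$ with $\|G\|=1$ and $\widehat G$ supported in a small ball. Take a real solution of $H\Theta=\lambda(\et\cdot\partial_{\et}p_0-p_0)$, and set
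$$
e_{\y,\et}(\mathbf z)=(2\pi)^{-n/2}\lambda^{3n/4}\,e^{i\Theta(\y,\et)+i\lambda\et\cdot(\mathbf z-\y)}\,G\bigl(\lambda^{1/2}(\mathbf z-\y)\bigr)\,.
$$
Define $Tu=\la u,e_{\y,\et}\ra$ on $\mathcal U$, for each fixed $x$. The range of $T^*$ consists of localized functions. If $c$ and the support of $\widehat G$ are small, then $T$ is an isometry on the functions localized to a given $\K$.

Expand the symbols of $P_0$ and $K$ about $(\y,\et)$, to first and to zeroth order respectively. This gives
$$
P_0e_{\y,\et}=iHe_{\y,\et}+\dots\,,\qquad Ke_{\y,\et}=\kappa\,e_{\y,\et}+\dots\,,
$$
where $\kappa=-\lambda^{1/2}\partial_r\g^{ij}(0,y)\eta_i\eta_j\ge0$. The omitted terms have the form of $e_{\y,\et}$, with $G$ replaced by functions in a bounded subset of Schwartz space. They define $L^2$ bounded transforms, by Schur's test (compare \cite{T2,S}). Hence $TP_0-i\partial_sT$ is bounded on $L^2$, and
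\begin{equation}\label{conj}
TP-LT\ \text{ and }\ PT^*-T^*L\ \text{ are bounded on $L^2$ in $|x|\le5$.}
\end{equation}
We apply Proposition \ref{model} along each flow line and integrate over the flow lines. Its constructions are measurable in this parameter, and we keep the same letters for the resulting direct integrals.

\begin{lemma}\label{embed}
On $x>0$ we have $\|T^*z\|_S\lesssim\|z\|_\X$.
\end{lemma}

\begin{proof}
Let $(p,q)$ be either of the pairs defining $S$. For functions of $(t,y)$, write $\|\cdot\|_*=\lambda^{-(\gamma-\theta/2)}\|\cdot\|_{L^p_tL^q_y}$. We claim that for $f$ on $\mathcal U$ and $\mu\ge1$,
\begin{equation}\label{modul}
\|T^*f\|_*\lesssim\mu^{(1-\theta)/2}\bigl(\|f\|+\mu^{-1}\|f_s\|\bigr)\,.
\end{equation}
Indeed, write $P_0=\lambda^{-1}(D_t^2-\Lambda_0^2)$ and $u=T^*f$. Since $D_t\gtrsim\lambda$ on $u$,
$$
\|(D_t-\Lambda_0)u\|\lesssim\|P_0u\|\lesssim\|f\|+\|f_s\|\,.
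$$
Define $p_1$ by $1/p_1=1/p-\theta/2$. The pair $(p_1,q)$ is sharp in dimension $n-1$, with exponent $\gamma-\theta/2$. On a time interval $I$ of length $1/\mu$, Duhamel's formula and \eqref{half} (Bernstein's inequality if $n=2$) give
$$
\|u\|_{L^{p_1}(I;L^q)}\lesssim\lambda^{\gamma-\theta/2}\mu^{1/2}\bigl(\|u\|_{L^2(I)}+\mu^{-1}\|(D_t-\Lambda_0)u\|_{L^2(I)}\bigr)\,.
$$
H\"older's inequality gains $\mu^{-\theta/2}$, and summing over $I$ proves \eqref{modul}.

Put $A=\|f\|$ and $B^2=\int|f|\,|f_s|$. Since $|a-b|^2\le2\bigl|\,a|a|-b|b|\,\bigr|$ for complex $a,b$, we have $\|f(s+h)-f(s)\|^2\lesssim|h|B^2$. The part of $f$ at $s$-frequency $\mu\ge2$ thus has norm $\lesssim\min(A,\mu^{-1/2}B)$. Summing \eqref{modul} over dyadic $\mu$ gives $\|T^*f\|_*\lesssim A+A^\theta B^{1-\theta}$, and so for every $x>0$
$$
x^{-\theta}\|T^*f\|_*\lesssim(1+x^{-1})A+B\,.
$$
Apply this to $f=xz_x(\cdot,x)$. By the Cauchy--Schwarz inequality, the right side has $L^2(dx)$ norm $\lesssim\|z\|_\X$. Finally, $z(x)=-\int_x^\infty z_x$, so Young's inequality on the multiplicative group gives
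$$
\|T^*z\|_{L^q(dx)}\lesssim\|x^{-\theta}T^*(xz_x)\|_{L^2(dx)}\,.
$$
The lemma follows from Minkowski's inequality, since $p,q\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Let $\beta\in C_c^\infty(0,2)$ equal $1$ near the part of $\operatorname{supp}\chi'$ in $x>0$. For a localized $u$ with $u,u_{xx}\in L^2$ on $x>0$, and with no boundary condition, put
$$
[u]=\|u\|+\|Pu\|_{S'+L^2}+\|\beta u\|_\HH\,.
$$
We claim that
\begin{equation}\label{green}
\|NTu^0-Tu^1\|_{\T'}\lesssim[u]\,.
\end{equation}
Let $\|f\|_\T=1$, and take $Z=\Pi v+z$ from Proposition \ref{model}(a). By \eqref{conj} and Lemma \ref{free}(b), $\|T^*v\|_S\lesssim1$. The operator $\Pi$ commutes with $T^*$ and is bounded on $S$. Together with Lemma \ref{embed}, this gives $\|\chi T^*Z\|_{S\cap L^2}\lesssim1$. The function $T\chi u$ is regular, so by \eqref{conj}
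$$
\la NTu^0-Tu^1,f\ra=\la Pu,\chi T^*Z\ra+\la T[\partial_x^2,\chi]u,Z\ra+O(\|u\|)\,.
$$
The middle term is $O(\|\beta u\|_\HH\|\beta Z\|_\HH)$, and \eqref{green} follows.

Now let $u$ be as in the theorem. One of its two traces vanishes and $N$ is an isomorphism, so
$$
\|Tu^0\|_\T+\|Tu^1\|_{\T'}\lesssim[u]\,.
$$
Let $F\in L^2$ be localized and supported in $x\ge0$, with $\|F\|_{S'}\le1$, and take $v,e$ from Lemma \ref{free}(a). Then \eqref{green}, applied to the restriction of $v$ to $x>0$, bounds $NTv^0-Tv^1$ in $\T'$. On $x<0$, where $F=0$, we have
$$
L_+T\chi v=T[\partial_x^2,\chi]v+O_{L^2}(1)\,,
$$
and the first term is bounded in $\HH'_c$. Proposition \ref{model}(b) bounds $Tv^0$ in $\T$, and therefore $Tv^1$ is bounded in $\T'$. By Green's formula on $x>0$,
$$
\la u,F\ra=\la Pu,v\ra-\la u,e\ra+\la Tu^1,Tv^0\ra-\la Tu^0,Tv^1\ra=O([u])\,.
$$
Thus $\|u\|_S\lesssim[u]$. By Lemma \ref{smooth},
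$$
\|u\|_S\lesssim\|u\|+\|Pu\|_{S'+L^2}+\|Pu\|_{S'+L^2}^{1/2}\|u\|_S^{1/2}\,.
$$
The left side is finite by the Bernstein and Sobolev inequalities, so \eqref{apriori} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schr}]
In Sections 2 and 3, replace $D_t^2$ by $\lambda D_t$, and $(D_t-i\epsilon)^2$ by $\lambda(D_t-i\epsilon)$. In the half-wave operators, replace $\Lambda$ and $\Lambda_0$ by $\Lambda^2/\lambda$ and $\Lambda_0^2/\lambda$. The sharp pairs are now those with $2/p=n\theta$, so $\gamma=1/p$. The estimates without boundary hold for these pairs by \cite{KT,KoT,BGT}. We have $p_0=\tau-\g^{ij}\eta_i\eta_j$ and $Ht=1$, and the pair $(p_1,q)$ in Lemma \ref{embed} is again sharp in dimension $n-1$. Lemma \ref{res} is used with $z^2=\lambda(\tau-i\epsilon)$. Nothing else changes, and we obtain the bounds in $S$ for $e^{it\Lambda^2/\lambda}\varphi(\Lambda/\lambda)$. Rescaling time by $\lambda$ removes the factors $\lambda^\gamma$ and $\lambda^{\tilde\gamma}$, and we sum over $\lambda$ as before.
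\end{proof}

\section{Estimates for the half-line model}

It remains to prove Proposition \ref{model}. We begin on the whole line. Put
$$
b(s,t)=\int_s^t\kappa\,,\qquad X(s,t)=\int_s^tb(s,\sigma)\,d\sigma\,.
$$
The unitary propagator $U(t,s)$ of $L$ multiplies the Fourier transform by $e^{-i(\xi^2(t-s)+2\xi X)}$ and by a constant, and then moves the frequency $\xi$ to $\xi+b$. The operators $L_\pm$ are invertible on $\mathcal S(\R^2)$ and on $\mathcal S'(\R^2)$, with
$$
L_+^{-1}F(t)=-i\int_{s<t}e^{s-t}\,U(t,s)F(s)\,ds\,,\qquad L_-^{-1}=(L_+^{-1})^*\,.
$$
Time reversal $w\mapsto\overline{w(-s,x)}$ exchanges $L_+$ and $L_-$, changes the sign of $\xi$, and replaces $\kappa(s)$ by $\kappa(-s)$.

Let $I$ run over the intervals $[k4^{-j},(k+1)4^{-j})$ with $j\ge0$, and put $\mu_I=|I|^{-1/2}$. Let $\mathcal B$ be the set of $\beta$ supported in $\frac12\le|\xi|\le2$ with $\|\beta\|_{C^3}\le1$. For $a\in\R$ define
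$$
\|w\|_{C(a)}^2=\sum_{|I|=1}\,\sup_{s\in I}\|w(s)\|^2+\sum_I\mu_I^{-1}\sup_{s\in I,\,\beta\in\mathcal B}\bigl|\bigl(\beta(D_x/\mu_I)w\bigr)(s,a)\bigr|^2\,.
$$

\begin{lemma}\label{cell}
Uniformly in $a$, $a'$ and $\kappa$, we have $\|L_\pm^{-1}F\|_{C(a')}\lesssim\|F\|_{C(a)'}$.
\end{lemma}

\begin{proof}
By convexity, it suffices to take for $F$ a finite sum of terms $c_I\delta(s-s_I)\phi_I$, at most one for each $I$, where
$$
s_I\in I\,,\qquad\phi_I=\mu_I^{-1/2}\beta_I(D_x/\mu_I)\delta_a\,,\qquad\beta_I\in\mathcal B\,,
$$
and of terms $\delta(s-s_I')g_I$, at most one for each unit interval. Here $\sum|c_I|^2+\sum\|g_I\|^2\le1$. We test against a sum of the same kind, built from times $t_J$ and functions $\phi'_J$ centered at $a'$.

Because of the factor $e^{s-t}$, we may restrict each family to one unit interval. It is then enough to prove that the matrix
$$
A_{IJ}=1_{s_I\le t_J}\,\la U(t_J,s_I)\phi_I,\phi'_J\ra
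$$
is bounded on $\ell^2$, and that
\begin{equation}\label{bessel}
\Bigl\|\sum c_I\,U(0,s_I)\phi_I\Bigr\|\lesssim\|c\|_{\ell^2}\,.
\end{equation}
The latter handles the terms containing $g_I$. Splitting the $\beta_I$, we may assume that each family is positive or negative, according to the sign of $\xi$ on the supports.

Suppose first that both families are positive and $a'\le a$. We show that $|A_{IJ}|$ is bounded on $\ell^2$. Write $s,\nu$ for $s_I,\mu_I$, and $t,\mu$ for $t_J,\mu_J$. The entry is a Fourier integral with phase $\xi^2(t-s)+\xi(2X+a-a')$, whose coefficients are nonnegative. It vanishes unless $\mu\ge\nu/4$, and integration by parts gives
$$
|A_{IJ}|\lesssim(\nu/\mu)^{1/2}\bigl(1+\nu^2(t-s)+\nu X(s,t)\bigr)^{-3}\,.
$$
The part with $\mu\le8\nu$ is bounded by Schur's test. For $\varsigma\ge1$, write $I\to J$ if
$$
\mu>8\nu\,,\qquad\mu/4\le b(s,t)\le2\mu\,,\qquad0\le t-s\le\varsigma\nu^{-2}\,,\qquad X(s,t)\le\varsigma/\nu\,.
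$$
The remaining part of $|A_{IJ}|$ is dominated by the sum over dyadic $\varsigma$ of $\varsigma^{-3}G_{IJ}$, where $G_{IJ}=(\nu/\mu)^{1/2}1_{I\to J}$. We show that $\|G\|\lesssim\varsigma^2$.

Fix $I$. For each $\mu$, the times $t$ allowed by $I\to J$ form an interval $E_\mu$, which contains at most $2+\mu^2|E_\mu|$ of the $t_J$ with $\mu_J=\mu$. Since $b\approx\mu$ on $E_\mu$ and $\partial_tX=b$,
$$
\sum_{J:\,I\to J}\mu_J^{-1}\lesssim\nu^{-1}+\sum_\mu\mu|E_\mu|\lesssim\varsigma/\nu\,.
$$
Now fix scales $\nu\le\nu'$, and consider the block of $GG^*$ indexed by $\mu_I=\nu$, $\mu_{I'}=\nu'$. By the last estimate, applied to $I'$, its entries are $O(\varsigma(\nu/\nu')^{1/2})$. An entry vanishes unless $I\to J$ and $I'\to J$ for some $J$. For each $I'$ there are $O(\varsigma)$ such $I$, because $|s_I-s_{I'}|\le\varsigma\nu^{-2}$.

Suppose that for a given $I$ there are $k_0$ such $I'$. Select $k\gtrsim k_0/\varsigma$ of them, with times $s_1<\dots<s_k$ separated by at least $2\varsigma\nu'^{-2}$. Let $t_1,\dots,t_k$ be the times of corresponding intervals $J$. Then $s\le t_1<s_2\le t_2<\cdots$, with $s_{j+1}-t_j\ge\nu'^{-2}$ and $b(s_j,t_j)\ge\nu'$. So $b(s,\cdot)\ge(j-1)\nu'$ on $[t_j,s_{j+1}]$, and
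$$
\varsigma/\nu\ \ge\ X(s,t_k)\ \ge\ \sum_{j<k}(j-1)/\nu'\,.
$$
Hence $k_0\lesssim\varsigma^{3/2}(\nu'/\nu)^{1/2}$. By Schur's test the block has norm $O(\varsigma^{9/4}(\nu/\nu')^{1/4})$. This decays geometrically in $\nu'/\nu$, so $\|G\|\lesssim\varsigma^2$, as claimed.

Taking the two families equal now gives \eqref{bessel} for positive families, and time reversal gives it for negative ones. In particular, the matrix without the factor $1_{s_I\le t_J}$ is always bounded. So it suffices in each case to bound either $A$ or its complementary part, where $t_J<s_I$.

For two positive families with $a'>a$, the complementary part is the adjoint of a matrix of the kind just treated. Two negative families reduce to two positive ones by time reversal. For families of opposite signs one of the two parts is zero, because frequencies can only increase with time.
\end{proof}

For $\beta\in C_c^\infty(\R)$, a Littlewood--Paley decomposition and integration in $a$ give $\|w\|+\|\beta w\|_\HH\lesssim\sup_a\|w\|_{C(a)}$. Thus Lemma \ref{cell} and duality yield
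\begin{equation}\label{maps}
\|\beta L_\pm^{-1}F\|_\HH\lesssim\|F\|\,,\qquad\|L_\pm^{-1}F\|_{C(0)}\lesssim\|F\|_{C(0)'+L^2+\HH'_c}\,.
\end{equation}

We now define the trace space. On $\R\times\R_+$ let
$$
\|z\|_V^2=\iint|z_x|^2+(1+\kappa x)|z|^2\,,\qquad V_0=\{z\in V:z^0=0\}\,,
$$
$$
\W=\{z\in V:z_s\in V_0'\}\,,\qquad\T=\{z^0:z\in\W\}\,,
$$
with the graph norm on $\W$ and the quotient norm on $\T$. Cutting off in $x$ and mollifying in $s$ shows that functions smooth in $s$, with bounded support in $x$, are dense in $\W$ and in $\W\cap V_0$. By Hardy's inequality, $m^{1/2}L^2\subset V_0'$.

Fix $\phi\in C_c^\infty(\R)$, supported in one of the two open half-lines, with $\int\phi=1$ and $\int\sigma\phi=0$. For $x>0$ write
$$
w_\psi(s,x)=\int\psi(\sigma)\,w(s,\sigma x)\,d\sigma\,.
$$
Let $d_I$ be the supremum of $|w_\psi(s,x)|$ over $s\in I$, over $\frac12\le\mu_Ix\le1$, and over
$$
\psi\in\{\phi',\,\phi'',\,\phi''',\,\sigma\phi,\,(\sigma\phi)'\}\,,
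$$
with $\psi=\phi$ also allowed when $|I|=1$. Put $\mathcal D(w)^2=\sum_I\mu_I^{-1}d_I^2$. This quantity depends only on the restriction of $w$ to the chosen side.

\begin{lemma}\label{trace}
We have $\mathcal D(w)\lesssim\|w\|_{C(0)}$. If $w\in L^2$ solves $L_\pm w=0$ on the chosen side, then its trace from that side satisfies $\|w^0\|_\T\lesssim\mathcal D(w)$.
\end{lemma}

Here the trace exists as a distribution in $s$, by the equation.

\begin{proof}
The five functions $\psi$ have integral zero. For $\mu=\mu_I$, the frequencies $|\xi|\approx\nu\ge1$ therefore contribute to $w_\psi$ at most
$$
C\min(\nu/\mu,\mu/\nu)\,\sup_{\beta\in\mathcal B}|(\beta(D_x/\nu)w)(s,0)|\,.
$$
Counting intervals, the operator taking the scale $\nu$ terms of $\|w\|_{C(0)}$ to the scale $\mu$ terms of $\mathcal D(w)$ has $\ell^2$ norm $O(\min(\nu/\mu,\mu/\nu)^{1/2})$. The frequencies $|\xi|\lesssim1$ contribute $O(\mu^{-1}\|w(s)\|)$. The first assertion follows.

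For the second, we use the identities
\begin{equation}\label{ident}
-i(\partial_s\pm1)w_\psi=x^{-2}w_{\psi''}+\kappa x\,w_{\sigma\psi}\,,\qquad x\partial_xw_\psi=-w_{(\sigma\psi)'}\,.
\end{equation}
Let $\rho(s)$ be the largest $\rho\le1$ with $\rho\,b(s-\rho^2,s+\rho^2)\le1$. Inclusion of intervals shows that $\rho^2$ is Lipschitz with constant $1$. For $0<x\le1$, let $d(s,x)$ be the largest $d_I$ with $\frac12\le\mu_Ix\le1$ and $\operatorname{dist}(s,I)\le4x^2$.

For such $I$ and $x$, the set of $s$ with $\operatorname{dist}(s,I)\le4x^2$ and $\rho(s)\ge x$ is covered by boundedly many intervals of length $2x^2$, on each of which $\int\kappa\le1/x$. It follows that
\begin{equation}\label{carl}
\iint_{x\le\rho(s)}m\,d^2\,dx\,ds\lesssim\mathcal D(w)^2\,.
\end{equation}

We claim that
\begin{equation}\label{point}
|w_\phi(s,x)|\lesssim d(s,x)\qquad\text{if }\ \rho(s)/2\le x\le\rho(s)\,.
\end{equation}
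If $\rho(s)=1$ this holds by definition. Otherwise the interval $J=[s-\rho^2,s+\rho^2]$ satisfies $x\int_J\kappa\approx1$ and $x^{-2}|J|\approx1$. Put $A_\psi(t)=e^{\pm(t-s)}w_\psi(t,x)$. By \eqref{ident} with $\psi=\phi$, we have $A_\phi(t)=A_\phi(s)+O(d)$ on $J$. Next take $\psi=\phi'$ in \eqref{ident}, and note that $\sigma\phi'=(\sigma\phi)'-\phi$. Integration over $J$ gives $\int_J\kappa x\,A_\phi\,dt=O(d)$, and \eqref{point} follows.

Let $\chi$ equal $1$ on $[0,\frac12]$ and vanish for $x\ge1$, and set $z=\chi(x/\rho(s))\,w_\phi$. Then $z^0=w^0$. By \eqref{ident}, \eqref{point}, and $|\rho'|\le1/\rho$,
$$
|z_x|\lesssim x^{-1}d\,,\qquad|(\partial_s\pm1)z|\lesssim m\,d\,.
$$
Hardy's inequality gives $\int(1+\kappa x)|z|^2dx\lesssim\int(x^2+\kappa x^3)|z_x|^2dx$. By \eqref{carl}, therefore, $\|z\|_\W\lesssim\mathcal D(w)$.
\end{proof}

If $F$ is supported on one side of $x=0$, we may apply Lemma \ref{trace} to $L_\pm^{-1}F$ on the other side. By \eqref{maps},
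\begin{equation}\label{oneside}
\|(L_\pm^{-1}F)^0\|_\T\lesssim\|F\|_{C(0)'+L^2+\HH'_c}\qquad\text{for such }F.
\end{equation}

We turn to the boundary value problem. Let $\widetilde z(a)=\int_0^\infty z(x)\,x^{-1/2-ia}dx$ be the Mellin transform, and let $\Pi_\pm$ multiply it by
$$
\pi_\pm(a)=\pi^{-1/2}\int_0^\infty e^{-(\varsigma\mp a)^2}d\varsigma\,.
$$
Then $\Pi_++\Pi_-=1$. Moreover $\Pi_\pm z(x)=\int k_\pm(\sigma)z(\sigma x)\,d\sigma$, where $k_\pm-\frac12\delta_1$ is a constant multiple of $\text{p.v.}\,\sigma^{-1/2}e^{-(\log\sigma)^2/4}/\log\sigma$. So $\Pi_\pm$ are bounded on $L^q(\R_+)$ for $1<q<\infty$, and are pseudodifferential operators of order $0$ on $(0,\infty)$.

\begin{lemma}\label{scaling}
There are an isomorphism $N=N_+:\T\to\T'$ and maps $Y_\pm:\T\to L^2(\R\times\R_+)$, with $N$, $N^{-1}$, $Y_\pm$ uniformly bounded, such that, with $N_-=N^*$,
\begin{equation}\label{weak}
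\la Y_\pm f,L_\mp u\ra=\la N_\pm f,u^0\ra-\la f,u^1\ra\qquad\text{for regular }u.
\end{equation}
The function $Y_\pm f$ is the only element of $L^2$ which satisfies \eqref{weak} for all $u\in C_c^\infty(\R\times[0,\infty))$ with $u^0=0$. Furthermore,
$$
\|\Pi_\mp Y_\pm f\|_\X\lesssim\|f\|_\T\,.
$$
\end{lemma}

\begin{proof}
For $0<\alpha=\arg\omega<\pi/2$, consider the operator $L^\omega=i\partial_s+\omega^{-2}\partial_x^2+\omega\kappa x+i$ and its form
$$
B^\omega(z,\zeta)=\la iz_s,\zeta\ra-\omega^{-2}\la z_x,\zeta_x\ra+\la(\omega\kappa x+i)z,\zeta\ra\,.
$$
This extends to a bounded form on $\W\times\W$, because
$$
\la z_s,\zeta\ra=2\la z_s,\,\zeta(x)-\zeta(2x)\ra-\la z(x/2)-z(x),\,\zeta_s\ra
$$
and both differences lie in $V_0$. Since $\kappa\ge0$, it is coercive:
\begin{equation}\label{coerc}
\operatorname{Im}B^\omega(z,z)=|\omega|^{-2}\sin2\alpha\,\|z_x\|^2+|\omega|\sin\alpha\,\|(\kappa x)^{1/2}z\|^2+\|z\|^2\,.
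\end{equation}
By the variational theory of parabolic equations \cite[Chapter 3]{LM}, $L^\omega:\W\cap V_0\to V_0'$ is an isomorphism. Each $f\in\T$ is thus the trace of a unique $Z^\omega\in\W$ with $L^\omega Z^\omega=0$. Locally uniformly in $\omega$, and uniformly in $\kappa$,
$$
\|Z^\omega\|_V\approx\|Z^\omega\|_\W\approx\|f\|_\T\,.
$$
The function $Z^\omega$ is holomorphic in $\omega$, and uniqueness gives $Z^{c\omega}(x)=Z^\omega(cx)$ for $c>0$.

Define $\la Nf,\zeta^0\ra=\omega B^\omega(Z^\omega,\zeta)$; the right side depends on $\zeta$ only through $\zeta^0$. It is holomorphic in $\omega$ and unchanged by $\omega\mapsto c\omega$, so it is independent of $\omega$. Taking $\omega=e^{i\pi/4}$, we see that $N$ is bounded, and by \eqref{coerc} that $|\la Nf,f\ra|\gtrsim\|f\|_\T^2$. So $N$ is an isomorphism, by the Lax--Milgram lemma.

For the same reason, $\omega^{1/2-ia}\widetilde{Z^\omega}(a)$ is independent of $\omega$. Call it $\widetilde Z(a)$. For $|\omega|=1$, \eqref{coerc} gives $\|Z^\omega\|^2\le|\la Nf,f\ra|$. By Fatou's lemma and dominated convergence, $Z\in L^2$ and $Z^\omega\to Z$ in $L^2$ as $\omega\to1$. Set $Y_+f=Z$. Integrating by parts in $B^\omega(Z^\omega,u)$ and letting $\omega\to1$ gives \eqref{weak}.

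The construction of $Y_-$ is the same, with $\omega$ replaced by $\bar\omega$ and the term $i$ by $-i$. The resulting form is the adjoint of $B^\omega$, so $N_-=N^*$. Uniqueness holds because $L$ is essentially self-adjoint on the stated test functions. This follows from Nelson's commutator theorem \cite[Theorem X.37]{RS}, using the Dirichlet operator $1-\partial_s^2-\partial_x^2+x^2$ for comparison.

Finally fix $\omega=e^{i\pi/4}$. The function $\pi_-(a)\omega^{1/2-ia}$ is entire and decays exponentially in every horizontal strip. Hence
$$
z=\Pi_-Z=\int k(\sigma)Z^\omega(s,\sigma x)\,d\sigma\,,
$$
where $k$ is smooth and, with all its derivatives, decreases rapidly at $0$ and $\infty$. The function $xz_x$ has the same form, with kernel $k_1=-(\sigma k)'$. Minkowski's inequality gives $\|m^{1/2}xz_x\|\lesssim\|Z^\omega\|_V$. The equation for $Z^\omega$ and one integration by parts give
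$$
ixz_{xs}=\frac{\omega^{-2}}{x}\int k_1'(\sigma)Z^\omega_x(s,\sigma x)\,d\sigma-\int k_1(\sigma)(\omega\kappa\sigma x+i)Z^\omega(s,\sigma x)\,d\sigma\,.
$$
So $\|m^{-1/2}xz_{xs}\|\lesssim\|Z^\omega\|_V$ as well. The bound for $\Pi_+Y_-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
(a) Let $\|f\|_\T=1$ and $Z=Y_-f$. The required identity is \eqref{weak}. Extend $Z$ by zero to $x<0$, and put $w=L_+^{-1}(2iZ)$. Then $\|w\|+\|Lw\|\lesssim1$, and $\|w^0\|_\T\lesssim1$ by \eqref{oneside}. On $x>0$ we have $L_+(w-Z)=0$, so the uniqueness in Lemma \ref{scaling} gives $w-Z=Y_+(w^0-f)$ there. Consequently
$$
Z=\Pi_-w+\Pi_+Y_-f-\Pi_-Y_+(w^0-f)\,,
$$
and the last two terms are bounded in $\X$.

Let $\chi_1\in C_c^\infty(-5,5)$ equal $1$ on $[-4,4]$, and put $v=\chi_1w$ and $\Pi=\Pi_-$. By \eqref{maps}, $v$ is bounded in $\HH$ and $Lv$ is bounded in $L^2+\HH'_c$. Let $\chi_2\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$. It remains to bound
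$$
z_1=\chi_2\,\Pi_-\bigl((1-\chi_1)w\bigr)=\int k(x,x')\,w(s,x')\,dx'
$$
in $\X$. Here $k$ is a fixed Schwartz function with compact support in $x$. Using the equation to eliminate $w_s$, we find
$$
\|z_1\|_\X\lesssim\|w\|+\|Lw\|+\|\kappa^{1/2}\la D_x\ra^{-1}w\|\,.
$$
Since $[L,\arctan D_x]=i\kappa\la D_x\ra^{-2}$, the square of the last term is $O(\|w\|\,\|Lw\|)$. Thus $Z=\Pi v+z$ on $0<x<2$, with $\|z\|_\X\lesssim1$. The bound for $\beta Z$ follows from $\|v\|_\HH+\|z\|+\|z_x\|\lesssim1$, where Hardy's inequality controls $\|z\|$.

(b) Put $h=Nu^0-u^1$ and $F=F_1+F_2$. Extend $F$ by zero to $x>0$, and extend $u$ to $x>0$ as $Y_+u^0$. By \eqref{weak}, the extension satisfies $L_+u=F+h\otimes\delta_0$ on $\R^2$. Hence
$$
u=L_+^{-1}F+w\,,\qquad w=L_+^{-1}(h\otimes\delta_0)\,.
$$
The first term belongs to $L^2$ and is continuous in $x$ with values in distributions. Its trace is bounded in $\T$ by \eqref{oneside}.

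The function $w$ belongs to $L^2$ and solves $L_+w=0$ on $x<0$. Define $\mathcal D$ using this side. By the first part of Lemma \ref{trace}, $\mathcal D(w)$ is a supremum of pairings $|\la w,F'\ra|$, where $F'\in C_c^\infty$ is supported in $x<0$ and $\|F'\|_{C(0)'}\lesssim1$. For such $F'$, \eqref{oneside} gives
$$
|\la w,F'\ra|=|\la h,(L_-^{-1}F')^0\ra|\lesssim\|h\|_{\T'}\,.
$$
So $\mathcal D(w)\lesssim\|h\|_{\T'}$. The second part of Lemma \ref{trace} gives $\|w^0\|_\T\lesssim\|h\|_{\T'}$, which completes the proof.
\end{proof}

\end{document}
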